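\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cn}{\mathcal N}
\newcommand{\cw}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\VolB}{VolB}
\DeclareMathOperator{\Cone}{Cone}

\title{\bf Manifold recognition for four-dimensional\\ Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly where a noncollapsed limit of four-manifolds with a lower Ricci bound is a topological manifold. A point has a Euclidean neighbourhood if and only if, near that point, all tangent cones are homeomorphic to $\R^4$ and the intersection form of the manifold part has finite rank.

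As a consequence, the conjecture of Anderson-Cheeger-Colding-Tian holds in four dimensions for all sequences with bounded second Betti number, and in particular for metrics on a fixed closed manifold. Such limits are in fact topological orbifolds with isolated singularities, except possibly where cones over the Poincar\'e homology sphere accumulate.
\end{abstract}

\tableofcontents

\section{Introduction}

A sequence of manifolds with a lower Ricci bound and a lower volume bound always has a Gromov-Hausdorff convergent subsequence, and a basic question is how far the limit can be from a manifold. In three dimensions it is always a manifold. This was proved by Simon and Topping \cite{ST} with a local Ricci flow, following earlier work of Simon \cite{Si}. In this paper we answer the question in four dimensions, where lower Ricci bounds are no longer preserved by the flow.

By a \emph{limit space} we mean a pointed Gromov-Hausdorff limit $X$ of complete Riemannian manifolds $(M_i^4,g_i,p_i)$ with
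\begin{equation}\label{hyp}
\left\{
\begin{aligned}
&\Ric_{g_i}\geq -3\\
&\VolB_{g_i}(p_i,1)\geq v_0>0.
\end{aligned}
\right.
\end{equation}
Bru\`e, Pigati and Semola \cite{BPS} proved that the cross-sections of the tangent cones at a point $x\in X$ are all homeomorphic to one spherical space form $\Sigma_x$.

Two ways are known in which $X$ can fail to be a manifold. The cross-section need not be a sphere, as one sees by blowing down the Eguchi-Hanson metric. Alternatively, infinitely many two-dimensional cycles can accumulate at a point, even though every tangent cone is homeomorphic to $\R^4$, as in the examples of Menguy \cite{Me}, which build on those of Perelman \cite{Pe}. Our main theorem says that there is no third way.

To state it, for an open set $U\subset X$ let $b(U)$ be the supremum of the ranks of the intersection forms on $H_2(O;\Q)$, taken over all open subsets $O\subset U$, connected or not, that are oriented topological four-manifolds.

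\begin{thm}[Recognition theorem]\label{main}
A point of a four-dimensional limit space $X$ has a neighbourhood homeomorphic to $\R^4$ if and only if it has an open neighbourhood $U$ such that
\begin{equation}\label{conditions}
\left\{
\begin{aligned}
&\Sigma_y\cong S^3\qquad\text{for all }y\in U\\
&b(U)<\infty.
\end{aligned}
\right.
\end{equation}
\end{thm}

\begin{rmk}
The second condition concerns only the part of $U$ that is already known to be a manifold. Nothing is assumed about the local topology at the remaining points, not even local contractibility.
\end{rmk}

Let $\mathcal S_0\subset X$ be the codimension four stratum, consisting of the points at which no tangent cone splits off a line. The conjecture of Anderson, Cheeger, Colding and Tian, as formulated in \cite[Conjecture 0.7]{CC1}, is that the interior of $X\setminus\mathcal S_0$ is a topological manifold. We write $b_2(M)=\dim H_2(M;\Q)$.

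\begin{cor}[Conjecture of Anderson, Cheeger, Colding, Tian in 4D, for bounded $b_2$]\label{ACCT}
Suppose that $X$ is the limit of a sequence satisfying \eqref{hyp} and $\sup_i b_2(M_i)<\infty$. Then the set of non-manifold points of $X$ is exactly the closure of $\{x:\Sigma_x\not\cong S^3\}$. In particular, the interior of $X\setminus \mathcal S_0$ is a topological manifold.
\end{cor}

We can also describe the singular points. Call $x$ a \emph{Poincar\'e point} if $\Sigma_x$ is the Poincar\'e homology sphere.

\begin{thm}[Orbifold theorem]\label{orbifold}
In the situation of Corollary \ref{ACCT}, the set of points with $H_1(\Sigma_x;\Z)\neq0$ is locally finite. Every point $x$ that is not an accumulation point of Poincar\'e points has a neighbourhood homeomorphic to the cone over $\Sigma_x$.
\end{thm}

By Bishop's inequality on the universal cover of the cross-section, a Poincar\'e point has volume density at most $1/120$. Thus a compact limit with bounded $b_2$, and with densities greater than $1/120$, is a topological orbifold with finitely many singular points. We have not been able to exclude the accumulation of Poincar\'e points in general. The difficulty is that the Poincar\'e sphere bounds a contractible topological four-manifold, so such points need not contribute to homology. This exception does not affect Theorem \ref{main} or Corollary \ref{ACCT}.

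Under a \emph{two-sided} Ricci bound, orbifold limits go back to Anderson \cite{An1} and Bando-Kasue-Nakajima \cite{BKN}, and the general case is due to Cheeger and Naber \cite{CN}. There the limit is a $C^{1,\alpha}$ Riemannian manifold away from isolated points. With a lower bound alone, the metric singular set can be two-dimensional and dense. Cheeger and Colding \cite{CC1} obtained charts near points of almost maximal density. The closest earlier work is \cite{BPS}, which proves a recognition theorem in three dimensions and deduces that limit spaces splitting off a line globally are manifolds. In our situation there is no global splitting. Approximate splittings appear and disappear, and change direction, from one point and scale to the next.

The proof of Theorem \ref{main} runs as follows. As in \cite{BPS}, Baire's theorem provides a piece of the non-manifold set along which $X$ is almost conical at every small scale. The central idea is that a cone that splits off a line has a \emph{canonical} homeomorphism to $\R^4$, which we build from the rigidity of convex surfaces (Section \ref{standard_sect}). These homeomorphisms are far from isometric. However, the transition maps between them are almost isometries of $\R^4$, and that is all that Reifenberg's iteration needs. Scales with no splitting are bridged by slow isotopies of $S^3$ (Section \ref{atlas_sect}). The iteration produces a map to $\R^4$ that is injective along the non-manifold set. Elsewhere, the condition on $b$ lets us straighten it to a homeomorphism by controlled topology (Sections \ref{local_sect} and \ref{main_sect}). This last step follows the methods of Grove-Petersen-Wu \cite{GPW} and of Perelman's stability theorem \cite{Ka}. In contrast to \cite{ST}, it gives no H\"older control on the charts.

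\section{Background results}

We write $B(x,r)$ for open balls and $A(x;r,s)=\{r<d(x,\cdot)<s\}$ for annuli. All convergent sequences are noncollapsed. When $X_i\to X$ we fix Gromov-Hausdorff approximations $\iota_i:X_i\to X$, and use them to compare maps defined on $X_i$ with maps defined on $X$. On compact sets, a continuous map from $X$ to a manifold is a uniform limit of continuous maps from $X_i$, by a partition of unity and a neighbourhood retraction. Blow-ups and limits of limit spaces are again limit spaces.

Let $\theta(x,r)$ be the volume of $B(x,r)$ divided by that of the corresponding hyperbolic ball. It is continuous in $x$, and increases to the \emph{density} $\theta(x)$ as $r\downarrow 0$. We use the following facts from Cheeger-Colding theory \cite{CC0,CC1}, all of which are local.
\begin{itemize}
\item Volume is continuous under convergence, and the splitting theorem holds in limits with nonnegative Ricci curvature. If such a limit has constant volume ratio about a point, then it is a metric cone with that point as a vertex. The vertices of a cone form a Euclidean factor.
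\item The singular set has Hausdorff dimension at most two, and no tangent cone is a half-space.
\item There is $\beta_0<1$ such that every point with $\theta(x)>\beta_0$ is a manifold point. If $y_i\to y$ and $y$ is regular, then balls of a fixed radius about the $y_i$ lie in uniformly bi-H\"older charts.
\end{itemize}

\begin{thm}[{\cite[Theorems 1.1, 1.6, 1.11 and Remark 1.12]{BPS}}]\label{BPSthm}
Suppose $\Cone(Z)$ is a limit space.
\begin{enumerate}
\item $Z$ is a topological three-manifold covered by $S^3$.
\item If $\Cone(Z)=\R\times\Cone(S)$, then $S$ is homeomorphic to $S^2$.
\item If limit spaces $\Cone(Z_i)$ converge to $\Cone(Z)$, vertex to vertex, then for large $i$ there are homeomorphisms $Z_i\to Z$ whose cones converge to the identity.
\end{enumerate}
\end{thm}

In the second case we call the cone \emph{split}. The surface $S$ is an Alexandrov space of curvature at least $1$, by \cite{Ke,LS}. Every tangent cone at a point of a split cone, or at a non-vertex point of any cone, is split.

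We need two results from geometric topology. Let $N$ be a topological four-manifold with a distance function. A map $f:V\to N$ is a \emph{$\de$-equivalence over} an open set $O$ if it is proper over $O$ and there is a map $g:O\to V$ such that $fg$ and $gf|_{f^{-1}(O)}$ are homotopic to the inclusions, through homotopies whose tracks have diameter less than $\de$ when measured in $N$.

\begin{thm}[Local $\alpha$-approximation, \cite{CF,FW}]\label{alpha}
Let $K\subset O\subset N$, with $K$ compact and $O$ open, and let $\ep>0$. There is $\de>0$ such that if $V$ is a topological four-manifold and $f:V\to N$ is a $\de$-equivalence over $O$, then some neighbourhood of $f^{-1}(K)$ has an open embedding into $N$ that is within $\ep$ of $f$.
\end{thm}

This is the local form in which Chapman and Ferry prove their theorem, handle by handle, in dimensions at least five. The extension to dimension four is in \cite{FW}. The statement also follows by applying the five-dimensional case to $f\times\mathrm{id}_\R$, and then Quinn's thin $h$-cobordism theorem \cite{Q}.

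\begin{thm}[{Edwards-Kirby, \cite[Theorem 5.1]{EK}}]\label{EKthm}
Let $K\subset O\subset N$ and $\ep$ be as above. There is $\de>0$ such that every embedding $O\to N$ within $\de$ of the inclusion agrees on $K$ with a homeomorphism of $N$ that is supported in $O$ and is within $\ep$ of the identity.
\end{thm}

If $K\subset B(0,20)\subset\R^4$ and $O$ is the $c$-neighbourhood of $K$, then $\de$ depends only on $c$ and $\ep$. Indeed, we may enlarge $K$ to a union of cubes from a fixed fine grid.

\begin{lemma}[Degree lemma]\label{degree}
Suppose smooth manifolds $M_i$ converge to $X$. Let $O\subset X$ be a connected oriented open set whose closure is compact and consists of manifold points, and let $f_i$ be continuous maps converging to the identity near $\overline O$. If the sets $f_i^{-1}(O)$ are oriented, then $f_i$ has degree $\pm1$ over $O$ for large $i$.
\end{lemma}

\begin{proof}
We compute the degree at a regular point $y\in O$. The uniformly bi-H\"older charts $h_i$ near $y$ subconverge to a chart $h$ of $X$. Their images contain $f_i^{-1}(y)$, and $h^{-1}f_ih_i$ converges to the identity.
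\end{proof}

\begin{lemma}\label{blemma}
The function $b$ is monotone, and is superadditive on disjoint sets. For a four-manifold $M$ we have $b(M)\leq b_2(M)$. If $x\in U$ and $b(U\setminus\{x\})<\infty$, then $b(B(x,r)\setminus\{x\})=0$ for small $r$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, intersection with a class in $H_2(O;\Q)$ is evaluation of an element of $H^2_c(O;\Q)$, which extends to $M$. Hence the kernel of $H_2(O;\Q)\to H_2(M;\Q)$ lies in the radical of the form. For the third, $b(U\setminus\{x\})$ is realised by finitely many compact cycles, and so by a set $O$ that misses a ball about $x$. Superadditivity applies to $O$ and this punctured ball.
\end{proof}

\section{Contractibility and local stability lemmata}\label{local_sect}

The first lemma is close to results of Huang and Huang \cite{HH} on fundamental groups of open four-manifolds. We give a direct proof.

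\begin{lemma}[The short loops lemma]\label{loops}
Suppose that limit spaces $X_i$ converge to $X$, that $y_i\to y$, and that some tangent cone at $y$ is split. Suppose that $B(y_i,\rho)$ is a manifold for some fixed $\rho>0$. Then for each $s>0$ there is $s'>0$ such that, for all large $i$, every loop in $B(y_i,s')$ contracts in $B(y_i,s)$.
\end{lemma}

\begin{proof}
If not, then for some $s<\rho$, and along a subsequence, there are loops in balls $B(y_i,s_i)$, with $s_i\to0$, that do not contract in $B(y_i,s)$. Approximate $X_i$ very closely by a smooth manifold $M_i$, and follow the loop by a loop in $M_i$. The new loop does not contract in $B(y_i,s/2)\subset M_i$, since a null-homotopy could be mapped back to $X_i$. It is a product of loops based at $y_i$ of length at most $5s_i$, so one of these does not contract either.

We now rescale by factors tending slowly to infinity. We may then assume that $(M_i,y_i)$ converges to a split cone, that the Ricci lower bounds tend to zero, and that there are nontrivial elements $\gamma_i\in\pi_1(B(y_i,R_i),y_i)$, with $R_i\to\infty$, represented by loops whose lengths tend to zero.

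Let $(\tilde M_i,\tilde y_i)$ be the universal cover of $B(y_i,R_i)$. As in \cite{An2}, the order of $\gamma_i$ is bounded. Otherwise $B(\tilde y_i,1)$ would contain arbitrarily many disjoint lifts of almost all of $B(y_i,1/2)$, contradicting Bishop's inequality. Passing to a power and a subsequence, we may assume that the order is a fixed prime $p$, and that $(\tilde M_i,\tilde y_i,\gamma_i)$ converges to a noncollapsed limit $(\tilde X,\tilde y,\gamma)$, with $\gamma\tilde y=\tilde y$.

The line through the vertex downstairs lifts to a line through $\tilde y$. Hence $\tilde X$ splits, and its $\R$-coordinate is the lift of the one downstairs, so is $\gamma$-invariant. Blowing up at $\tilde y$, we may assume that $\tilde X=\R\times\Cone(\tilde S)$, with $\gamma$ acting by an isometry of $\tilde S$. Here $\tilde S$ is a closed Alexandrov surface of curvature at least $1$. If it is a projective plane, then $\gamma$ has a fixed point on it, and one more blow-up replaces $\tilde S$ by the suspension of a circle. We may therefore assume that $\tilde S\cong S^2$.

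A periodic homeomorphism of $S^2$ is conjugate to an orthogonal map \cite{CK}. So there is a homeomorphism $\Psi:\tilde X\to\R^4$, with $|\Psi|=d(\tilde y,\cdot)$, that conjugates $\gamma$ to an orthogonal map. Approximate $\Psi$ on large balls by smooth maps $\Psi_i$ from $\tilde M_i$, and average to make them $\Z_p$-equivariant. Because $\Z_p$ acts freely on $\tilde M_i$, a small equivariant perturbation makes $0$ a regular value. The zeros of $\Psi_i$ then come in orbits of size $p$. If $p$ is odd, both actions preserve orientation, so the signs are constant on each orbit. In every case the degree of $\Psi_i$ over the unit ball is divisible by $p$, which contradicts Lemma \ref{degree}.
\end{proof}

\begin{lemma}[The contractibility lemma]\label{contract}
Suppose that limit spaces $(X_i,x_i)$ converge to a split cone $(W,o)$, with $o$ a vertex, and that $B(x_i,R_i)$ is a manifold with $b=0$, where $R_i\to\infty$. Write $B(r)$ and $A(r,s)$ for balls and annuli about $x_i$. Given $0<a_1<a_2<a_3<a_4$, the following hold for large $i$.
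\begin{enumerate}
\item Any two points of $A(a_2,a_3)$ can be joined in $A(a_1,a_4)$, and any loop in $A(a_2,a_3)$ contracts there.
\item The inclusion $B(a_1)\subset B(a_2)$ induces zero on integral homology, and on cohomology with any coefficients, in positive degrees.
\item This inclusion induces zero on $\pi_q$ for $1\leq q\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{loops} applies at every point of $W$, and by compactness its constants are uniform on bounded sets. Balls and annuli about $o$ are connected and simply connected. Given a loop in $X_i$, follow it by a loop in $W$, fill that loop with a disc, and triangulate the disc finely. Transfer the one-skeleton back to $X_i$, and fill in the resulting short loops. This proves Part 1, and the case $q=1$ of Part 3. In particular, our balls are orientable, and the inclusion of each in any larger one is zero on $H_1$.

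Let $z$ be an integral $q$-cycle in $B(a_1)$, with $q\in\{2,3\}$. Choose $a_1<s_1<s_2<s_3<a_2$, and set $K=\{d(x_i,\cdot)\leq a_1\}$. The Poincar\'e dual of $z$ is represented by a class
$$\zeta\in H^{4-q}(B(a_2),B(a_2)\setminus K).$$
Its image in $H^{4-q}(B(s_3))$ vanishes. For $q=3$, this is because $H_1(B(s_3))\to H_1(B(a_2))$ is zero. For $q=2$, the hypothesis $b=0$ says that $\zeta$ evaluates to zero on $H_2(B(a_2))$. Its image in $H^2(B(a_2))$ therefore lies in $\mathrm{Ext}(H_1(B(a_2)),\Z)$, and dies in $B(s_3)$ for the same reason.

Consequently, on $B(s_3)$ the class $\zeta$ is the coboundary of some $\xi\in H^{3-q}(A(a_1,s_3))$. By Part 1, the restriction of $\xi$ to $A(s_1,s_2)$ is zero if $q=2$, and is constant if $q=3$. Hence $\zeta$ vanishes in $H^{4-q}_c(B(s_2))\cong H_q(B(s_2))$, so $z$ bounds. Higher homology vanishes because the balls are connected noncompact four-manifolds. Applying this across an intermediate radius, the universal coefficient theorem gives the statement on cohomology.

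Finally, we show by induction on $q$ that each inclusion of balls factors, up to homotopy, through a $q$-connected complex. For $q=1$ we use the universal cover of the larger ball. Suppose that $B(s)\subset B(a_2)$ factors through a $(q-1)$-connected complex $P$, where $a_1<s<a_2$. The obstruction to lifting to the $q$-connected cover of $P$ lies in $H^q(B(s);\pi_q(P))$, and it vanishes on $B(a_1)$ by Part 2.
\end{proof}

\begin{lemma}[The local stability lemma]\label{stability}
Suppose that limit spaces $X_i$ converge to $X$, and let $K\subset X$ be compact. Suppose that some neighbourhood of $K$ is a manifold in which every point has a split tangent cone. Suppose also that, for some $\rho>0$, the set $\{d(\iota_i(\cdot),K)<\rho\}$ lies in an open subset of $X_i$ that is a manifold with $b=0$. Then for some $\rho'>0$ and all large $i$, there are open embeddings into $X$, defined on open sets containing $\{d(\iota_i(\cdot),K)<\rho'\}$, that converge to the identity.
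\end{lemma}

\begin{proof}
Let $y$ be near $K$, let $y_i\to y$, and let $s>0$. There is $s'>0$ such that, for large $i$, the inclusion $B(y_i,s')\subset B(y_i,s)$ is zero on $\pi_q$ for $1\leq q\leq4$. Otherwise a diagonal sequence converging to a split tangent cone at $y$ would contradict Lemma \ref{contract}. By compactness, $s'$ is uniform on a compact neighbourhood of $K$.

Let $f_i$ be continuous maps converging to the identity on this neighbourhood. The uniform local connectivity just established allows the usual skeleton-by-skeleton construction of controlled homotopy inverses \cite{Pt}. It shows that $f_i$ is a $\de_i$-equivalence over a fixed smaller neighbourhood of $K$, with $\de_i\to0$. Now apply Theorem \ref{alpha}.
\end{proof}

\section{Standard charts on split cones}\label{standard_sect}

Fix $v\in(0,\beta_0)$. Let $\cw$ be the set of pointed limit spaces $(\Cone(Z),o)$ with $Z\cong S^3$ and with vertex density in $[v,\beta_0]$. It is compact by Theorem \ref{BPSthm}. A \emph{model chart} on such a cone is the cone $\Psi:\Cone(Z)\to\R^4$ over a homeomorphism $Z\to S^3$. Thus $\Psi$ commutes with dilations, and $|\Psi|=d(o,\cdot)$.

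\begin{lemma}[Standard charts]\label{standard}
On each split cone in $\cw$ we can single out a nonempty class of model charts, called \emph{standard}, which is natural under isometries and has the following properties.
\begin{enumerate}
\item Every sequence of split cones in $\cw$ with standard charts subconverges to a split cone with a standard chart.
\item If $o$ and $o'$ are vertices of the same cone $W$, possibly equal, and $\Psi$, $\Psi'$ are standard charts for $(W,o)$, $(W,o')$, then $\Psi'=I\circ\Psi$ for some isometry $I$ of $\R^4$.
\end{enumerate}
In particular, a standard chart preserves the distance from every vertex.
\end{lemma}

\begin{proof}
We use three classical facts \cite{Al,Po}. First, every two-sphere of nonnegative Alexandrov curvature is isometric to the boundary of a convex body in $\R^3$, or to a doubled planar convex domain. Second, every isometry between the boundaries of two convex bodies extends to an isometry of $\R^3$. Third, Hausdorff convergence of convex bodies implies convergence of the intrinsic metrics on their boundaries, a planar limit being counted twice.

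Let $\mathcal D$ be the space of convex bodies $D$ with centroid at the origin, such that $\partial D$ has curvature at least $1$ and area $4\pi\beta$, with $\beta\in[v,\beta_0]$. A doubled planar domain does not have curvature at least $1$. Hence $\mathcal D$ is compact, and for each split cone $\R\times\Cone(S)\in\cw$ there is an isometry $j:S\to\partial D$, with $D\in\mathcal D$, that is unique up to $O(3)$. Let $\pi_D:\partial D\to S^2$ be radial projection.

We must correct $\pi_D$ near the bodies for which the cone splits a second line. These are the \emph{spindles}, the surfaces of revolution isometric to the spherical suspension of a circle of length $2\pi\beta$. They form a closed subset of $\mathcal D$, and since $\beta<1$ each has a well-defined axis $\pm e$. On a spindle, consider the map to $S^2$ that preserves both the longitude and the intrinsic distance from the poles. It is obtained from $\pi_D$ by applying an odd increasing homeomorphism $f_\beta$ to the latitude, and $f_\beta$ depends continuously on $\beta$.

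Extend the map $D\mapsto e\otimes e$ from the spindles to a continuous map from $\mathcal D$ to the symmetric matrices, and average to make it $O(3)$-equivariant. Let $\chi(D)$ be the gap between the two largest eigenvalues, truncated at $1$. If $\chi(D)>0$, let $\Theta_D$ be the homeomorphism of $S^2$ that preserves longitudes about the top eigenline and acts on latitudes by $\chi f_\beta+(1-\chi)\mathrm{id}$. If $\chi(D)=0$, let $\Theta_D$ be the identity. Then $\Theta_D$ is continuous and equivariant in $D$. We define the standard charts to be the maps
$$O\circ\big(\mathrm{id}_\R\times\Cone(\Theta_D\circ\pi_D\circ j)\big),\qquad O\in O(4),$$
for all choices of splitting and of $j$. Part 1 follows from the compactness of $\mathcal D$.

For Part 2, suppose first that the vertices of $W$ form a line. Then the splitting is unique up to sign, and changing the vertex just translates the first coordinate. Otherwise $W$ is the product of $\R^2$ with a cone of angle $2\pi\beta<2\pi$. For every choice of splitting, $S$ is then a spindle. In polar coordinates, every standard chart is
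$$(u,\varrho,\vartheta)\mapsto (u,\varrho e^{i\vartheta/\beta})\in\R^2\times\R^2,$$
up to $O(4)$. Changing the vertex translates $u$.
\end{proof}

\section{An atlas along the non-manifold set}\label{atlas_sect}

Let $\cn$ denote the closed set of non-manifold points of a limit space $X$. We call $(x,r)$ \emph{$\de$-pinched} if $x\in\cn$, $r\leq\de^2$ and $b(B(x,r/\de))=0$, and if
$$\Sigma_a\cong S^3,\qquad \theta(a)\geq v,\qquad \theta(a)-\theta(a,r/\de)\leq\de$$
for every $a\in\cn\cap B(x,r/\de)$.

A \emph{pinched sequence} is a sequence of spaces $(r_i^{-1}X_i,x_i)$ such that $(x_i,r_i)$ is $\de_i$-pinched, with $\de_i\to0$. It subconverges to a cone, and every limit of non-manifold points is a vertex. \emph{The cone lies in $\cw$.} To see this, note that the spaces $(s^{-1}X_i,x_i)$, for $0<s\leq r_i$, form a continuous path that stays uniformly close to the compact set of cones with density in $[v,\beta_0]$. By Theorem \ref{BPSthm}, $\cw$ is both open and closed in that set. As $s\downarrow0$ the path approaches $\cw$, so it is close to $\cw$ throughout.

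Fix $\la\in(0,10^{-3}]$ and $\ep\in(0,1)$. An \emph{$\ep$-chart at $(x,r)$} is a continuous map $\Psi:B(x,20r)\to\R^4$, with $\Psi(x)=0$, such that
\begin{enumerate}
\item[(a)] $\big||\Psi|-d(x,\cdot)\big|\leq\ep r$, and the image of $\Psi$ is $\ep r$-dense in $B(0,20r)$;
\item[(b)] on the set $\{y\in B(x,10r): d(y,\cn)>\la r/10\}$, the map $\Psi$ is within $\ep r$ of an open embedding.
\end{enumerate}

\begin{rmk}\label{open}
Suppose a pinched sequence converges to $W$, and $\Psi_i$ are continuous maps with $\Psi_i(x_i)=0$ that, after rescaling, are within $\ep/3$ of a fixed model chart of $W$ on the ball of radius $20$. Then $\Psi_i$ is an $\ep$-chart for large $i$. Condition (a) is clear. For (b), apply Lemma \ref{stability} to the points of $\overline{B(o,10)}$ at distance at least $\la/10$ from the limit of the non-manifold sets. This compact set does not contain $o$.
\end{rmk}

Given $x_0\in\cn$ and $r_0>0$, set $r_k=\la^kr_0$ and $E=\cn\cap\overline{B(x_0,r_0)}$. Choose $\{x_0\}=E_0\subset E_1\subset\cdots$, where for $k\geq1$ the set $E_k$ is a maximal $r_k$-separated subset of $E$. A \emph{node} is a pair $\nu=(x,k)$ with $x\in E_k$. It has \emph{centre} $x$, \emph{level} $k$, and ball $B_\nu=B(x,20r_k)$.

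\begin{lemma}[The atlas lemma]\label{atlas}
There is $\de=\de(v,\la,\ep)>0$ such that the following holds. If $(x,r_0)$ is $\de$-pinched for all $x\in E$, then we can choose an $\ep$-chart $\Psi_\nu$ at $(x,r_k)$ for each node $\nu=(x,k)$, so that
\begin{equation}\label{dist}
\big||\Psi_\nu(y)-\Psi_\nu(a)|-d(y,a)\big|\leq4\ep r_k\qquad\text{for }y\in B_\nu,\ a\in\cn\cap B_\nu,
\end{equation}
and so that, whenever $\mu$ has level $k$ or $k+1$ and centre within $10r_k$ of $x$, there is an isometry $I$ of $\R^4$ with
\begin{equation}\label{compat}
|\Psi_\mu-I\circ\Psi_\nu|\leq\ep r_k\qquad\text{on }B_\mu\cap B_\nu.
\end{equation}
\end{lemma}

\begin{proof}
Call a continuous map $\Psi:B(x,20r)\to\R^4$, with $\Psi(x)=0$, a \emph{$\tau$-copy} of a model chart $\Psi'$ on $W'$ if $|r^{-1}\Psi-\Psi'\circ\iota|\leq\tau$ for some pointed $\tau$-approximation $\iota$ from the ball of radius $1/\tau$ in $(r^{-1}X,x)$ to $W'$. Such a copy exists whenever $(r^{-1}X,x)$ is sufficiently close to $W'$. The closeness required is uniform over the standard charts.

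{\bf Claim 1:} If $\tau$ and $\de$ are small, then $\tau$-copies of standard charts are $\ep$-charts, and satisfy \eqref{dist} and \eqref{compat} among themselves.

\emph{Proof of Claim 1:} Take counterexamples with $\tau,\de\to0$. By Lemma \ref{standard}, the copies subconverge to standard charts on one and the same cone. Their centres converge to vertices, as do all non-manifold points. The claim follows from Remark \ref{open} and Part 2 of Lemma \ref{standard}. \hfill$//$

{\bf Claim 2:} Given a compact family of model charts, the following holds for small $\tau$. If a pinched sequence converges to $W$ and carries $\tau$-copies of members of the family, then a subsequence of the rescaled copies is within $\ep/10$ of a fixed model chart of $W$.

\emph{Proof of Claim 2:} Pass to a subsequence along which the members of the family converge to $(W',\Psi')$, and the approximations in the definition of a copy converge, up to an error $O(\tau)$, to a map $W\to W'$. This map is an $O(\tau)$-approximation. By Part 3 of Theorem \ref{BPSthm} and the compactness of $\cw$, it is as close as we like, for small $\tau$, to the cone over a homeomorphism of cross-sections. The composition of this cone with $\Psi'$ is the required model chart, because the family is equicontinuous. \hfill$//$

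Fix $\tau$ so that Claims 1 and 2 hold for the standard charts. Choose one model chart on each $W\in\cw$, and a tolerance $\tau_W$ for it from Claim 2. By compactness, finitely many of these have the property that, for small $\de$, every $\de$-pinched pair carries a $\tau_W$-copy of one of them. We call these copies, together with the $\tau$-copies of standard charts, \emph{anchors}. The conclusion of Claim 2 holds for any sequence of anchors, so by Remark \ref{open} anchors are $\ep$-charts when $\de$ is small.

{\bf Claim 3:} There is an integer $m$ such that, for small $\de$, any two anchors at $(x,r_k)$ and $(x,r_{k+m})$ can be joined by $\ep$-charts at $(x,r_j)$, $k<j<k+m$, with consecutive charts satisfying \eqref{compat}.

\emph{Proof of Claim 3:} Otherwise, for each $m$ there are counterexamples with $\de$ as small as we please. Choose one for which a single map to a cone $W_m\in\cw$ is a $1/m$-approximation at each of the $m+1$ scales. Pass to a subsequence with $W_m\to W$, and compose with cones over approximations of the cross-sections. We obtain maps $\iota_m$ to $W$ whose errors, relative to each of these scales, tend uniformly to zero.

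By Claim 2, we may assume that the two anchors are within $\ep/10$ of $\Psi'\circ\iota_m$ and $\Psi''\circ\iota_m$, relative to their own scales, for fixed model charts $\Psi'$ and $\Psi''$. Composing the second anchor with a reflection does not affect \eqref{compat}, so we may assume that $\Psi'$ and $\Psi''$ induce the same orientation. Orientation-preserving homeomorphisms of $S^3$ are isotopic to the identity \cite{Fi}. There are therefore model charts $\Psi'=\Psi^0,\Psi^1,\ldots,\Psi^n=\Psi''$, with consecutive ones within $\ep/10$ on $B(o,20)$.

For $m>n$, use at level $k+j$ a close continuous approximation of $\Psi^{\min(j,n)}\circ\iota_m$. For large $m$ these are $\ep$-charts, by Remark \ref{open}, and consecutive ones satisfy \eqref{compat}. This is a contradiction. \hfill$//$

We now assemble the atlas. For each $x\in E$ and each integer $l\geq0$, choose an anchor at $(x,r_{lm})$, taking a $\tau$-copy of a standard chart whenever one exists. Call the block of levels $[lm,(l+1)m]$ \emph{split for $x$} if such a copy exists at each of its levels. In that case use these copies throughout the block. Otherwise fill in the block by Claim 3.

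Suppose that $\cn$ contains a point whose distance from $x$ lies in $[\ep\la r_k,20r_k/\la]$. If $\de$ is small, then every block containing $k$ is split for $x$. Indeed, a limit of counterexamples would be a cone with two distinct vertices, and so would split.

It follows that if $\Psi_\nu$ is not a copy of a standard chart, then $\cn\cap B_\nu\subset B(x,\ep r_k)$, and \eqref{dist} follows from (a). In \eqref{compat}, if the two centres differ then their distance lies in $[r_{k+1},10r_k]$. Both charts are then copies of standard ones, and Claim 1 applies. If the centres agree, then the two levels lie in a common block, and Claim 1 or Claim 3 applies.
\end{proof}

\section{Proof of the Recognition Theorem \ref{main}: sufficiency}\label{main_sect}

Suppose that \eqref{conditions} holds on $U$, but that $U$ meets $\cn$. Shrinking $U$ about a point of $\cn$, we may assume that $b(U)=0$, by Lemma \ref{blemma}, and that $\theta\geq v>0$ on $U$.

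Throughout this section $C$ denotes universal constants. We will choose a universal $\la\leq10^{-3}$, then a small $\eta$ depending on $\la$. We set $\ep=\eta\la^2$, and take $\de$ from Lemma \ref{atlas}.

The density is lower semicontinuous, so the sets
$$\{a\in\cn\cap U:\ \theta(a)-\theta(a,1/j)\leq\de\},\qquad j=1,2,\ldots,$$
are closed in $\cn\cap U$, and they cover it. By Baire's theorem, one of them contains a relative neighbourhood of some point $x_0$. For small $r_0$, Lemma \ref{atlas} therefore applies at $x_0$. We will show that $x_0$ is a manifold point, which is a contradiction.

For each node of level $k+1$, choose a \emph{parent} of level $k$ whose centre is within $r_k$ of its own. Given an invertible affine map $T_\nu$ of $\R^4$, write $|w|_\nu=|(DT_\nu)^{-1}w|$.

{\bf Claim 1:} There are invertible affine maps $T_\nu$ and a continuous map $F:B(x_0,20r_0)\to\R^4$ such that, for each node $\nu$ of level $k$,
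\begin{equation}\label{Fest}
|F-T_\nu\Psi_\nu|_\nu\leq C\eta r_k\qquad\text{on }B_\nu.
\end{equation}
If $\mu$ has level $j\geq k$ and $B_\mu$ meets $B_\nu$, then $|\cdot|_\mu$ and $|\cdot|_\nu$ agree up to a factor $2^{j-k+1}$.

\emph{Proof of Claim 1:} This is a form of Reifenberg's iteration, cf.\ \cite[Appendix 1]{CC1}. At level $0$ let $T_\nu$ be the identity, and let $F_0=\Psi_\nu$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$. Once the maps $T_\mu$ of level $k\geq1$ have been chosen, we define
$$F_k=\frac{\sum_\mu\chi(|\Psi_\mu|/r_k)\,T_\mu\Psi_\mu}{\sum_\mu\chi(|\Psi_\mu|/r_k)}\qquad\text{on }\{d(\cdot,E)<2r_k\},$$
summing over nodes of level $k$. The denominator is at least $1$, and by Bishop-Gromov at most $C$ terms are nonzero near any point. We will arrange inductively that, for every node $\nu$ of level $k\geq1$,
\begin{equation}\label{induct}
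|F_{k-1}-T_\nu\Psi_\nu|_\nu\leq\eta r_k\qquad\text{on }B_\nu.
\end{equation}

Assume this at level $k$, and fix $\nu=(x,k)$. Let $\mu$ be a node of the same level with centre within $10r_k$ of $x$. Take $I_\mu$ from \eqref{compat}, and set $S_\mu=T_\nu^{-1}T_\mu I_\mu$. Applying \eqref{induct} to both nodes gives
$$|S_\mu w-w|\leq C\eta r_k(1+\|DS_\mu\|)$$
on $\Psi_\nu(B(x,10r_k))$, which is $\ep r_k$-dense in $B(0,9r_k)$. Hence
\begin{equation}\label{Sest}
\|DS_\mu-\mathrm{id}\|\leq C\eta\qquad\text{and}\qquad|S_\mu(0)|\leq C\eta r_k.
\end{equation}
On $B(0,3r_k)$, define the smooth map
$$G(w)=\frac{\sum_\mu\chi(|I_\mu w|/r_k)\,S_\mu w}{\sum_\mu\chi(|I_\mu w|/r_k)},$$
summing over these $\mu$. By \eqref{Sest} we have $\|DG-\mathrm{id}\|\leq C\eta$ and $\|D^2G\|\leq C\eta/r_k$. By \eqref{compat} we have $|T_\nu^{-1}F_k-G\Psi_\nu|\leq C\ep r_k$ on $B(x,2r_k)$. For $k=0$ the same estimates hold with $G$ the identity.

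Now let $\nu'$ have parent $\nu$, and use \eqref{compat} to choose an isometry $I$ with $|\Psi_\nu-I\Psi_{\nu'}|\leq\ep r_k$ on $B_{\nu'}$. Define $T_{\nu'}$ to be the first-order Taylor polynomial of $T_\nu GI$ at $0$. Then $|\cdot|_{\nu'}$ and $|\cdot|_\nu$ agree up to a factor $1+C\eta$, and on $B_{\nu'}$ we have
$$|F_k-T_{\nu'}\Psi_{\nu'}|_{\nu'}\leq C\eta\,r_{k+1}^2/r_k+C\ep r_k\leq C\la\,\eta r_{k+1}.$$
We fix $\la$ so that $C\la\leq1$. This closes the induction.

To compare the norms of $\mu$ and $\nu$ in the claim, pass from $\mu$ to its ancestor of level $k$. If $k=0$, this is $\nu$. Otherwise its parent and the parent of $\nu$ have centres within $10r_{k-1}$, so \eqref{Sest} applies to them. The total factor is at most $(1+C\eta)^{j-k+3}\leq2^{j-k+1}$.

Finally, choose continuous $\zeta_j:X\to[0,1]$, supported in $\{d(\cdot,E)<2r_j\}$ and equal to $1$ on $\{d(\cdot,E)\leq r_j\}$, and set
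$$F=F_0+\sum_{j\geq1}\zeta_j(F_j-F_{j-1}).$$
On $B_\nu$ we have $\zeta_j=1$ for $j<k$. For $j\geq k$, the $j$th term has $|\cdot|_\nu$-norm at most $2^{j-k+1}\eta r_j$, by \eqref{induct}. So the series converges uniformly, and \eqref{Fest} holds. \hfill$//$

Combining \eqref{Fest} with \eqref{dist}, we obtain
\begin{equation}\label{Fdist}
\big||F(y)-F(a)|_\nu-d(y,a)\big|\leq C\eta r_k\qquad\text{for }y\in B_\nu,\ a\in\cn\cap B_\nu.
\end{equation}

The map $F$ need not be injective away from $\cn$, and we now straighten it there. For $\nu=(x,k)$ and $3\leq t\leq10$, define
$$V_\nu(t)=\{y\in B(x,tr_k):\ d(y,\cn)>r_{k+1}/t\}.$$
If $y\in B(x_0,r_0/2)\setminus\cn$, then there is a node $(x,k)$ with
\begin{equation}\label{cover}
r_{k+1}<d(y,\cn)\leq r_k\qquad\text{and}\qquad d(y,x)\leq2r_k,
\end{equation}
so the sets $V_\nu(3)$ cover $B(x_0,r_0/2)\setminus\cn$. By condition (b) and \eqref{Fest}, there are open embeddings $\phi_\nu:V_\nu(10)\to\R^4$ with $|\phi_\nu-F|_\nu\leq C\eta r_k$.

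{\bf Claim 2:} There is a continuous open map $\Phi:\bigcup_\nu V_\nu(3)\to\R^4$ that is injective on each $V_\nu(3)$ and satisfies $|\Phi-F|_\nu\leq\eta'r_k$ there, where $\eta'\to0$ as $\eta\to0$.

\emph{Proof of Claim 2:} The sets $V_\nu(10)$ can overlap only if their levels differ by at most one. We can therefore colour the nodes with $N=N(\la)$ colours so that those of the same colour have disjoint sets $V_\nu(10)$. Put $h=7/(2N)$. There is $c=c(\la)>0$ such that the following two statements hold for small $\eta$, for $t\leq10-h$, and for $\nu$ of level $k$.
\begin{enumerate}
\item[(i)] If $y,y'\in V_\nu(10)$, $|F(y)-F(y')|_\nu\leq cr_k$ and $y\in V_\mu(t)$, then $y'\in V_\mu(t+h/2)$.
\item[(ii)] If $y\in V_\nu(t)$, then $\phi_\nu(V_\nu(t+h))$ contains the $|\cdot|_\nu$-ball of radius $cr_k/2$ about $\phi_\nu(y)$.
\end{enumerate}
For (i), apply \eqref{Fdist} to whichever of $\mu$ and $\nu$ has the lower level, or to $\nu$ if the levels agree. It shows that the distances from $y$ and $y'$ to the centre of $\mu$, and to $\cn$, differ by at most $C(c+\eta)r_k/\la$. For (ii), the image of $\phi_\nu$ meets the ball in an open set. By (i), the preimage of the ball lies in $V_\nu(t+h/2)$, whose closure is compact in $V_\nu(10)$. So this open set is also closed in the ball.

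Set $t_l=10-2hl$, and let $\Omega_l(t)$ be the union of the sets $V_\mu(t)$ with colour at most $l$. We construct continuous open maps $\Phi_l:\Omega_l(t_l)\to\R^4$ such that, for every node $\mu$, of level $j$ say, $\Phi_l$ is injective on $\Omega_l(t_l)\cap V_\mu(t_l)$ and satisfies $|\Phi_l-F|_\mu\leq\eta_lr_j$ there. Here $\eta_l\to0$ as $\eta\to0$. The case $l=0$ is empty.

Let $\nu$ have colour $l+1$ and level $k$. Put $t'=t_l-h$, and let $K$ be the closure of $\phi_\nu(V_\nu(t')\cap\Omega_l(t'))$. By (i) and (ii), the map $\Phi_l\circ\phi_\nu^{-1}$ is defined and injective on the $cr_k/4$-neighbourhood of $K$ in the norm $|\cdot|_\nu$. It is within $(\eta_l+C\eta)r_k$ of the inclusion. Apply Theorem \ref{EKthm}, with its uniform constant, in the coordinates $r_k^{-1}T_\nu^{-1}$. This gives a homeomorphism $e_\nu$ of $\R^4$, close to the identity at scale $r_k$, with
$$e_\nu\phi_\nu=\Phi_l\qquad\text{on }V_\nu(t')\cap\Omega_l(t').$$
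Define $\Phi_{l+1}$ to be $\Phi_l$ on $\Omega_l(t_{l+1})$, and $e_\nu\phi_\nu$ on each $V_\nu(t_{l+1})$ of colour $l+1$. This is a well-defined open map. It is close to $F$ as required, because overlapping sets have comparable scales and norms.

Suppose that $y,y'\in V_\mu(t_{l+1})$ have the same image. If both lie in $\Omega_l(t_{l+1})$, then they are equal by induction. Otherwise we may assume that $y\in V_\nu(t_{l+1})$ for some $\nu$ of colour $l+1$. Since $F(y)$ and $F(y')$ are close, (i) gives $y'\in V_\nu(t')$. Hence $\Phi_{l+1}(y')=e_\nu\phi_\nu(y')$, whichever part of the definition applies to $y'$, and so $y=y'$. The claim follows with $\Phi=\Phi_N$. \hfill$//$

Restrict $\Phi$ to $B(x_0,r_0/2)\setminus\cn$, and extend it to $B(x_0,r_0/2)$ by setting $\Phi=F$ on $\cn$. If $B_\nu$ meets $V_\mu(3)$, and $\nu$ has level $k$, then $\mu$ has level at least $k-1$. The comparison of norms in Claim 1 therefore gives
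\begin{equation}\label{Phiest}
|\Phi-F|_\nu\leq C\eta'r_k/\la\qquad\text{on }B_\nu\cap B(x_0,r_0/2).
\end{equation}
In particular, $\Phi$ is continuous at the points of $\cn$.

{\bf Claim 3:} If $\eta$ is small, then $\Phi$ is injective.

\emph{Proof of Claim 3:} Suppose that $\Phi(y)=\Phi(y')$. We show by induction on $k$ that, for every node $(x,k)$ with $d(x,y)\leq2r_k$, we have $d(x,y')<3r_k$. This is clear for $k=0$. For $k\geq1$, the inductive hypothesis places both points in the ball of the parent. Applying \eqref{Phiest} and \eqref{Fdist} to the parent, with $a=x$, we find that $|d(x,y)-d(x,y')|<r_k$.

If $y\in\cn$, then there are such nodes at every level, and so $y'=y$. If not, choose $\nu$ as in \eqref{cover}. Then $y'\in B(x,3r_k)$, and \eqref{Phiest} and \eqref{Fdist} give $d(y',\cn)>r_{k+1}/3$. Both points thus lie in $V_\nu(3)$, where $\Phi$ is injective. \hfill$//$

Hence $\Phi$ embeds the compact ball $K=\{d(x_0,\cdot)\leq r_0/4\}$. Let $O\subset\R^4$ be an open ball about $\Phi(x_0)$ that misses the image of $\{d(x_0,\cdot)=r_0/4\}$. The set $\cn$ lies in the singular set, so $\Phi(K\cap\cn)$ is compact and has topological dimension at most two. It therefore does not separate $O$ \cite[Chapter IV]{HW}. The set $O\cap\Phi(K\setminus\cn)$ is nonempty, and is both open and closed in $O\setminus\Phi(K\cap\cn)$. It follows that $O\subset\Phi(K)$. Thus $x_0$ has a neighbourhood homeomorphic to $O$, contradicting $x_0\in\cn$. \hfill$\Box$

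\section{Isolated singular points, and necessity}

\begin{lemma}[Conical neighbourhoods]\label{conical}
Suppose that $U$ is an open neighbourhood of $x$ in a limit space, and that $U\setminus\{x\}$ is a manifold with $b<\infty$. Then $x$ has a neighbourhood homeomorphic to the cone over $\Sigma_x$, with $x$ corresponding to the vertex.
\end{lemma}

\begin{proof}
By Lemma \ref{blemma} we may assume that $b(U\setminus\{x\})=0$. Set $s_k=2^{-k}$. Every subsequence of $(s_k^{-1}X,x)$ subconverges to a tangent cone, and Lemma \ref{stability} applies to its annuli. For all large $k$ we can therefore choose tangent cones $\Cone(Z_k)$, approximations $\iota_k$ from $(s_k^{-1}X,x)$ to them with errors tending to zero, and open embeddings
$$\phi_k:A(x;s_k/8,8s_k)\to\Cone(Z_k)\qquad\text{with}\qquad\sup d(\phi_k,\iota_k)\to0.$$
The image of $\phi_k$ meets the connected annulus $\{1/7<|y|<7\}$ in a nonempty open and closed set, and so contains it. Let $D_k$ be the union of $B(x,s_k/4)$ and $\phi_k^{-1}\{|y|\leq1\}$. These are nested compact neighbourhoods that shrink to $x$, with frontiers $S_k=\phi_k^{-1}\{|y|=1\}$.

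We claim that, for all large $k$, the region between $S_k$ and $S_{k+1}$ is homeomorphic to $\Sigma_x\times[0,1]$. If not, pass to a subsequence of exceptions along which $Z_k$, and hence also $Z_{k+1}$, converges to some $Z$. Identify both with $Z$ by Part 3 of Theorem \ref{BPSthm}. The map $y\mapsto\phi_k\phi_{k+1}^{-1}(2y)$ then converges to the identity near $\{|y|=1/2\}$. By Theorem \ref{EKthm}, a homeomorphism supported near this hypersurface carries it to $\phi_k(S_{k+1})$. So the region is a product after all.

Stacking these products identifies $D_k\setminus\{x\}$ with $\Sigma_x\times[0,\infty)$ for large $k$. The lemma follows by taking one-point compactifications.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Suppose that $U$ is homeomorphic to $\R^4$. Then $b(U)=0$, and Lemma \ref{conical} applies at each $y\in U$. The cone over $\Sigma_y$ is thus a manifold at its vertex. This forces $\Sigma_y$ to be simply connected, so $\Sigma_y\cong S^3$.
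\end{proof}

\section{Proof of the Anderson, Cheeger, Colding, Tian conjecture for bounded $b_2$}

\begin{proof}[Proof of Corollary \ref{ACCT}]
Let $x\in X$ and $x_i\to x$. For some $r>0$, the balls $B(x_i,2r)\subset M_i$ are orientable, by the uniform local orientability theorem of Brena, Bru\`e and Pigati \cite{BBP}. (This is not needed if the $M_i$ are orientable.)

Let $O\subset B(x,r)$ be an oriented manifold. Its intersection form is dual to the cup product on $H^2_c(O;\Q)$, and is the direct sum of the forms of its components. Take finitely many classes, each supported in one component, whose cup product matrix is nondegenerate. Pull them back to $M_i$ by continuous maps converging to the identity. By Lemma \ref{degree}, this changes the block of each component by at most a sign. Lemma \ref{blemma} now gives
\begin{equation}\label{bbound}
b(B(x,r))\leq\sup_ib_2(M_i)<\infty.
\end{equation}
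The first assertion follows from Theorem \ref{main}. If $x\notin\mathcal S_0$, then some tangent cone at $x$ is split, so $\Sigma_x\cong S^3$ by Theorem \ref{BPSthm}. This gives the second.
\end{proof}

\section{Proof of the Orbifold Theorem \ref{orbifold}}

Topology alone cannot bound the number of singular points. For example, $S^4$ contains arbitrarily many disjoint projective planes, each with a neighbourhood bounded by a quaternionic space form. We need one more geometric input, for which we use harmonic sections, in the spirit of the work of Li and Tam on ends \cite{LT}.

\begin{lemma}[The covering lemma]\label{covering}
For each $v>0$ there is $\La>1$ such that the following is true. Let $M^4$ be complete with $\Ric\geq-3$ and $\VolB(x,1)\geq v$, and let $0<\La^2\rho\leq R\leq1/\La$. If a finite covering of $A(x;\rho,2R)$ has a section over $A(x;R/\La,2R)$, then it has a section over $A(x;\La\rho,R)$.
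\end{lemma}

\begin{proof}
Constants $C$ depend only on $v$, and $o(1)$ refers to $\La\to\infty$. Write $r=d(x,\cdot)$. Choose smooth domains $D'$ and $D$ with $\overline{B(x,\rho)}\subset D'\subset B(x,2\rho)$ and $B(x,R)\subset D\subset\subset B(x,2R)$. The Dirichlet Green function $G$ of $D$, with pole $x$, satisfies $G\leq Cr^{-2}$, and $G\geq r^{-2}/C$ for $r\leq R/2$, by the estimates of \cite{LY}.

Consider the flat orthogonal bundle whose fibre at each point has the sheets of the covering as an orthonormal basis. Let $u$ be the harmonic section on $D\setminus D'$ that vanishes on $\partial D'$ and equals the given section on $\partial D$. Extend it by zero to $D'$. Then $|u|\leq1$, and $\Delta|u|^2\geq2|\nabla u|^2$ weakly on $D$, so
\begin{equation}\label{green}
\int_DG\,|\nabla u|^2\leq1.
\end{equation}

Let $\psi$ be the distance from $u$ to the nearest basis vector, so that $|\nabla\psi|\leq|\nabla u|$. Let $s$ be the infimum of the radii beyond which $\psi<1/4$ in $D$. Beyond $s$, the nearest basis vector defines a section of the covering, so it suffices to show that $s<\La\rho$. Suppose not.

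Wherever $e$ is a section of the covering, $|u-e|$ is subharmonic. Comparing it with a multiple of $G$, first for the given section and then for the new one, we obtain
\begin{equation}\label{psiest}
s\leq CR/\La\qquad\text{and}\qquad\psi\leq Cs^2/r^2\quad\text{for }r\geq s.
\end{equation}

By the Bochner formula, $w=|\nabla u|^2+3|u|^2$ is subharmonic on $D\setminus\overline{D'}$. There are at least $(\log\La)/C$ dyadic annuli between the radii $8\rho$ and $s/\sqrt\La$. So by \eqref{green} and the mean value inequality, there is a radius $\sigma$ in this range at which $w\leq C/(\sigma^2\log\La)$. In the same way, $w\leq C/R^2$ at radius $R/2$. Comparison with $G$ now gives
$$w\leq\frac C{r^2\log\La}+\frac C{R^2}\qquad\text{for }\sigma\leq r\leq R/2.$$

Using \eqref{psiest}, fix $L=L(v)\geq2$ so that $\psi\leq1/16$ for $r\geq Ls/2$. The bound on $w$, together with \eqref{green} on $B(x,\sigma)$, shows that
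$$\int_{B(x,Ls)}|\nabla\psi|^2=o(1)s^2.$$
By the Poincar\'e inequality, $\psi$ is within $o(1)$ of a constant, in mean square, on $B(x,Ls)$. However, $\psi\leq1/16$ on a definite fraction of this ball. There is also a point $y$ at radius $s$ with $\psi(y)\geq1/4$, and the bound on $w$ gives $\psi\geq1/8$ on $B(y,s/2)$. This is a contradiction for large $\La$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
Suppose that points $y_j\neq x$ with $H_1(\Sigma_{y_j};\Z)\neq0$ converge to $x$. After rescaling by $d(x,y_j)^{-1}$, they subconverge to a non-vertex point of a tangent cone at $x$. Passing to a subsequence, we can therefore find $R_j\to0$ and $L_j\to\infty$ such that $(R_j^{-1}X,y_j)$ converges to a split cone at a vertex, and the balls $B(y_j,2L_jR_j)$ are disjoint.

Choose $y_{j,i}\in M_i$ converging to $y_j$. By Lemma \ref{blemma} and the bound on $b_2$, for all but finitely many $j$ there are infinitely many $i$ with $b(B(y_{j,i},L_jR_j))=0$. Take $\La$ from Lemma \ref{covering}. We fix a large such $j$, write $R=R_j$, and work in $M_i$ for large such $i$, with balls $B(\cdot)$ and annuli $A(\cdot,\cdot)$ centred at $y_{j,i}$. Set $m=|H_1(\Sigma_{y_j};\Z)|$. By Lemma \ref{contract}, we may assume that
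\begin{itemize}
\item $B(3R)$ is orientable, and $H^2(B(4R);\Z_m)\to H^2(B(3R);\Z_m)$ is zero;
\item loops in $A(R/\La,2R)$ contract in $A(R/2\La,3R)$.
\end{itemize}
Let $\Cone(Z)$ be a tangent cone at $y_j$. For a suitable small $\rho$, and for large $i$, there is a continuous map $f:A(\rho,10\La\rho)\to Z$ that approximates the angular coordinate of this cone.

Let $a\in H^1(Z;\Z_m)$. The Mayer-Vietoris coboundary of $f^*a$ lies in $H^2(B(4R);\Z_m)$, and so vanishes on $B(3R)$. Hence $f^*a$ is the difference of the restrictions of two classes
$$a_{\rm in}\in H^1(B(10\La\rho);\Z_m)\qquad\text{and}\qquad a_{\rm out}\in H^1(A(\rho,3R);\Z_m).$$
The covering defined by $a_{\rm out}$ is trivial over $A(R/\La,2R)$. By Lemma \ref{covering}, $a_{\rm out}$ vanishes on $A(\La\rho,R)$. Thus on $A(\La\rho,10\La\rho)$, every class $f^*a$ is the restriction of a class on the ball $B(10\La\rho)$.

The linking form of $Z$ is nondegenerate and $m>1$. So there are $a,a'\in H^1(Z;\Z_m)$ with $a\cup\beta a'\neq0$ in $H^3(Z;\Z_m)$, where $\beta$ is the integral Bockstein. Let $S\subset A(\La\rho,10\La\rho)$ be a regular level set of a smoothing of the distance function from $y_{j,i}$. By Lemma \ref{degree}, $f|_S$ has degree $\pm1$, and so $f^*(a\cup\beta a')$ is nonzero on $S$. But this class extends over the ball, in which $S$ bounds. This contradiction proves the first assertion of the theorem.

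A three-dimensional spherical space form with $H_1=0$ is either $S^3$ or the Poincar\'e sphere. So if $x$ is not an accumulation point of Poincar\'e points, then $\Sigma_y\cong S^3$ for all $y\neq x$ near $x$. By Corollary \ref{ACCT} and \eqref{bbound}, a punctured neighbourhood of $x$ is a manifold with $b<\infty$. Lemma \ref{conical} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} A.D. Alexandrov, \emph{Intrinsic geometry of convex surfaces.} Selected works, Part II. Chapman \& Hall/CRC, 2006.

\bibitem{An1} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds.} J. Amer. Math. Soc. {\bf 2} (1989).

\bibitem{An2} M. Anderson, \emph{On the topology of complete manifolds of nonnegative Ricci curvature.} Topology {\bf 29} (1990).

\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth.} Invent. Math. {\bf 97} (1989).

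\bibitem{BBP} C. Brena, E. Bru\`e and A. Pigati, \emph{Lower Ricci curvature bounds and orientability of spaces.} Preprint, 2024.

\bibitem{BPS} E. Bru\`e, A. Pigati and D. Semola, \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below.} Duke Math. J.; numbering as in arXiv:2405.03839.

\bibitem{CF} T.A. Chapman and S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms.} Amer. J. Math. {\bf 101} (1979).

\bibitem{CC0} J. Cheeger and T.H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products.} Ann. of Math. {\bf 144} (1996).

\bibitem{CC1} J. Cheeger and T.H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I.} J. Differential Geom. {\bf 46} (1997).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture.} Ann. of Math. {\bf 182} (2015).

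\bibitem{CK} A. Constantin and B. Kolev, \emph{The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere.} Enseign. Math. {\bf 40} (1994).

\bibitem{EK} R.D. Edwards and R.C. Kirby, \emph{Deformations of spaces of imbeddings.} Ann. of Math. {\bf 93} (1971).

\bibitem{FW} S. Ferry and S. Weinberger, \emph{Curvature, tangency, and controlled topology.} Invent. Math. {\bf 105} (1991).

\bibitem{Fi} G.M. Fisher, \emph{On the group of all homeomorphisms of a manifold.} Trans. Amer. Math. Soc. {\bf 97} (1960).

\bibitem{GPW} K. Grove, P. Petersen and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology.} Invent. Math. {\bf 99} (1990).

\bibitem{HH} H. Huang and X.-T. Huang, \emph{Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open 4-manifolds.} Preprint, 2025.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory.} Princeton University Press, 1941.

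\bibitem{Ka} V. Kapovitch, \emph{Perelman's stability theorem.} Surveys in Differential Geometry XI (2007).

\bibitem{Ke} C. Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem.} J. Math. Pures Appl. {\bf 103} (2015).

\bibitem{LT} P. Li and L.-F. Tam, \emph{Harmonic functions and the structure of complete manifolds.} J. Differential Geom. {\bf 35} (1992).

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator.} Acta Math. {\bf 156} (1986).

\bibitem{LS} A. Lytchak and S. Stadler, \emph{Ricci curvature in dimension 2.} J. Eur. Math. Soc. {\bf 25} (2023).

\bibitem{Me} X. Menguy, \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type.} Geom. Funct. Anal. {\bf 10} (2000).

\bibitem{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers.} In Comparison geometry, MSRI Publ. {\bf 30} (1997).

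\bibitem{Pt} P. Petersen, \emph{A finiteness theorem for metric spaces.} J. Differential Geom. {\bf 31} (1990).

\bibitem{Po} A.V. Pogorelov, \emph{Extrinsic geometry of convex surfaces.} Amer. Math. Soc., 1973.

\bibitem{Q} F. Quinn, \emph{Ends of maps. III. Dimensions 4 and 5.} J. Differential Geom. {\bf 17} (1982).

\bibitem{Si} M. Simon, \emph{Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below.} J. Reine Angew. Math. {\bf 662} (2012).

\bibitem{ST} M. Simon and P.M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces.} Geom. Topol. {\bf 25} (2021).

\end{thebibliography}

\end{document}
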